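\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\p}{\partial}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\tb}{\operatorname{tb}}
\numberwithin{equation}{section}

\title[Overtwisted Ends and the Adjunction Inequality]{Overtwisted
Concave Ends and the Adjunction Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which almost complex $4$--manifolds with an overtwisted concave
end are Liouville cobordisms, and which are symplectic caps: in both cases
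this happens exactly when a suitable embedded surface violates the adjunction
inequality.  This solves the four-dimensional existence problem in the two
cases not covered by the $h$--principle of Eliashberg and Murphy, where the
convex end is tight or empty.  As a consequence, a compact connected oriented
$4$--manifold with connected boundary is a symplectic cap if and only if
$b^+>0$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This note concerns the question of which $4$--manifolds carry symplectic
forms with a prescribed overtwisted concave boundary.  Contact structures
will always be positive and cooriented.  By a \emph{cobordism} we mean a
compact, connected, oriented $4$--manifold $W$ with
$$
\p W = Y_+ \sqcup (-Y_-),
$$
together with contact structures $\xi_\pm$ on $Y_\pm$, where $Y_-$ is
connected and nonempty, and $Y_+$ is connected or empty.  We consider
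symplectic forms $\omega$ on $W$ that have a primitive $\lambda$ near $\p W$
restricting to contact forms for~$\xi_\pm$.  If $Y_+ \ne \emptyset$ and
$\lambda$ extends to a global primitive, we speak of a \emph{Liouville
structure}.  If $Y_+ = \emptyset$, we speak of a \emph{cap structure}, and
define its \emph{class} to be
$$
\kappa = [\omega - d(h\lambda)] \in H^2(W,Y_-;\RR) \cong H_2(W;\RR),
$$
where $h$ is a cutoff function equal to $1$ near~$Y_-$.  Stokes' theorem gives
$\kappa^2 = \int_W \omega^2 + \int_{Y_-} \lambda\wedge d\lambda > 0$.

An almost complex structure $J$ on $W$ is \emph{adapted} if it induces the
given orientation and the oriented planes $\xi_\pm$ are complex lines.
Homotopies of such structures are understood to stay adapted.  Liouville and
cap structures have compatible adapted almost complex structures, unique up
to homotopy, so it makes sense to say that they are homotopic to~$J$.
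A \emph{surface} in $W$ will be compact, oriented and properly embedded, with
boundary a (possibly empty) positively transverse link in~$Y_+$.  Its
\emph{defect} is
$$
\delta(F) = \chi(F) + F\cdot F - \langle c_1(J), F\rangle ,
$$
where the last two terms are taken relative to any one trivialization of
$\xi_+$ along~$\p F$.  Complex curves have defect zero, and the
\emph{adjunction inequality} is the statement $\delta(F) \le 0$.  On a closed
manifold, a symplectic form tends to enforce this inequality.  With an
overtwisted concave end, the relation is reversed.

\begin{mainthm}
Let $W$ be a cobordism with $\xi_-$ overtwisted, and let $J$ be an adapted
almost complex structure.
\begin{enumerate}
\item
If $Y_+ \ne \emptyset$, then $J$ is homotopic to a Liouville structure if and
only if $W$ contains a connected surface $F$ with $\p F \ne \emptyset$,
$[F] = 0 \in H_2(W,Y_+;\ZZ)$ and $\delta(F) > 0$.
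\item
If $Y_+ = \emptyset$, then $J$ is homotopic to a cap structure if and only if
$W$ contains a closed connected surface $F$ with $F \cdot F > 0$ and
$\delta(F) > 0$.  A rational class $\kappa$ is the class of such a cap
structure if and only if $F$ can be chosen dual to a positive multiple
of~$\kappa$.
\end{enumerate}
\end{mainthm}

\begin{remark}
In case~(1), $F$ is homologous relative to its boundary to a Seifert surface
$S \subset Y_+$, and $\delta(F) = \chi(F) + \slk(\p F,S)$.  The condition is
therefore a failure of the slice-Bennequin inequality, and it involves
neither $J$ nor~$\xi_-$.  So on a given cobordism, either every homotopy
class of adapted almost complex structures is realized or none is.  In
case~(2), the set of realized classes is open and the theorem determines its
rational points; we make no claim about individual irrational classes.
\end{remark}

Every contact $3$--manifold has symplectic caps \cite{EH02,Gay02} and
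receives a Weinstein cobordism from every overtwisted one \cite{EH02}, but
these constructions do not allow one to prescribe~$W$.  The problem with $W$
and $J$ prescribed was taken up by Eliashberg and Murphy \cite{EM23}.  Above
dimension four, they proved that an overtwisted concave end and a nonempty
convex end are enough for the existence of a Liouville structure in each
formal class.  In dimension four their result needs the convex end to be
overtwisted too, and gauge theory shows that some restriction is
unavoidable~\cite{MR06}.  The case of an empty convex end appears in
\cite{EM23} as the problem of constructing symplectic forms on a closed
manifold $X$ with a single \emph{overtwisted cone point}, that is, cap
structures on the complement of a ball with overtwisted boundary.  As far as
we know, no necessary and sufficient condition was available in dimension
four for either a tight or an empty convex end.

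The criterion can often be checked, as the following consequences show.

\begin{cor}
\label{cor:bplus}
A compact, connected, oriented $4$--manifold with nonempty connected boundary
admits a cap structure, for some contact structure on the boundary, if and
only if $b^+ > 0$.  On a closed connected oriented $4$--manifold, every
rational class of positive square contains a symplectic form with one
overtwisted cone point.
\end{cor}

\begin{cor}
\label{cor:symplectic}
Let $(X,\omega_0)$ be a closed connected symplectic $4$--manifold with
$[\omega_0]$ rational, and let $J$ be an almost complex structure on the
complement of a point, inducing the same orientation.  Then $J$ is homotopic
to a symplectic form in the class $[\omega_0]$ with one overtwisted cone
point if and only if
$$
c_1(J) \cdot [\omega_0] < c_1(\omega_0) \cdot [\omega_0].
$$
\end{cor}

\begin{cor}
\label{cor:CP2}
If $\xi_-$ is overtwisted, $Y_+ \ne \emptyset$ and $W$ has $\CP^2$ as a
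connected summand, then every adapted almost complex structure is homotopic
to a Liouville structure, whether or not $\xi_+$ is tight.
\end{cor}

On a K3 surface, for instance, Corollary~\ref{cor:symplectic} excludes every
$J$ with $c_1(J)\cdot[\omega_0] \ge 0$, although the Seiberg-Witten invariant
of the associated spin$^c$ structure vanishes unless $c_1(J)=0$.

The two directions of the theorem have separate proofs.  For existence, we
follow Gay and Kirby \cite{GK04} in declaring a surface to be symplectic and
using overtwisted flexibility on its complement; a similar use of divisors
occurs in \cite{EM23}.  The difficulty is that a concave neighborhood of the
surface typically has tight boundary, and in \cite{GK04} passing from there
to an overtwisted level creates circles along which the form vanishes.  A
positive defect lets us add tubes to the surface first, and the compressing
disks of the tubes then supply this passage without any singularity.

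\begin{prop}
\label{prop:reduce}
Let $F_0$ be a surface as in case (1) or (2) of the main theorem.  Then
$\delta(F_0) = 2n$ for some $n \ge 1$.  Choose disjoint arcs
$a_1,\ldots,a_n$ in the interior of $W$ that meet $F_0$ exactly in their
endpoints, and let $Z$ be the complement of an open regular neighborhood of
$Y_+ \cup F_0 \cup \bigcup a_i$.  Then the new boundary component $Y'$ of
$Z$ has an overtwisted contact structure $\xi'$ such that, after a homotopy
of~$J$:
\begin{enumerate}
\item[(a)] $J|_Z$ is adapted to $\xi_-$ and $\xi'$;
\item[(b)] if $J|_Z$ is homotopic to a Liouville structure, then $J$ is
homotopic to a Liouville structure in case~(1), and to a cap structure with
class dual to $[F_0]$ in case~(2).
\end{enumerate}
\end{prop}

This is proved in \S\ref{sec:concave}.  It also gives a short proof of the
case where both ends are overtwisted, so we will not need to quote
\cite{EM23}.  For the converse, we construct a Donaldson surface in $W$ and
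close it off at the concave end by a page of an open book, lifted to the
symplectization.  (Closed Donaldson surfaces in caps were considered by Li,
Mak and Yasui~\cite{LMY17}.)  The page can be made to contain the boundary of
an overtwisted disk, along which we then compress.

\begin{prop}
\label{prop:compress}
Suppose $\xi_-$ is overtwisted and $J$ is compatible either with a Liouville
structure $\omega$, or with a cap structure $\omega$ whose class lifts to
$\kappa \in H^2(W,Y_-;\ZZ)$.  In the first case set $\kappa = 0$.  Then for
large $k$ there is a possibly disconnected surface $F$ dual to $k\kappa$ such
that $\delta(F) = 2$ and $\omega$ has positive integral over each closed
component of~$F$.
\end{prop}

Proposition~\ref{prop:compress} is proved in \S\ref{sec:donaldson}, where we
also finish the proof of the main theorem and deduce the corollaries.

\section{Concave neighborhoods}
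\label{sec:concave}

We begin with some properties of the defect.  A trivialization $\tau$ of
$\xi_+$ along $\p F$ frames the normal bundle of $F$ there, and together with
a vector field transverse to $Y_+$ it trivializes $\det_\CC TW$.  This defines
$F\cdot F$ and $\langle c_1(J),F\rangle$ as relative Euler numbers.  They
depend only on the class of $F$ in $H_2(W,\p F)$, and their difference is
independent of~$\tau$.  The same definition applies to surfaces with
boundary $B_+ - B_-$ for positively transverse links $B_\pm \subset Y_\pm$,
and the defect is then additive under composition of cobordisms.  If $F$ is
complex, the splitting of $TW|_F$ into tangent and normal bundles gives
$\delta(F)=0$.  Any $F$ is complex for some adapted almost complex structure
on a neighborhood of $Y_+ \cup F$, and the Chern classes of two such
structures differ by twice a relative class, so $\delta(F)$ is always even.

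Three operations on surfaces will be used.
\begin{enumerate}
\item[(i)]
Adding a \emph{tube} along an arc preserves the homology class and lowers
the defect by~$2$.
\item[(ii)]
Since $Y_+$ is connected, any two components of $\p F$ can be moved by a
transverse isotopy of $\p F$ so that they run parallel through a Darboux
ball.  Inserting a positive crossing there adds a \emph{band} to $F$ in a
collar of~$Y_+$.  This lowers $\chi$ by $1$, and raises the writhe, and hence
$F\cdot F - \langle c_1(J),F\rangle$, by~$1$.  Both $\delta(F)$ and
$[F] \in H_2(W,Y_+)$ are preserved.
\item[(iii)]
Let $F$ be closed and connected, with normal bundle $N$ of Euler number
$e>0$.  If $\sigma$ is a section of $N^{\otimes m}$ with exactly $me$ zeros,
all transverse, then $\{ v^{\otimes m} = \sigma\} \subset N$ is a connected
surface in the class $m[F]$ with Euler characteristic $m\chi(F) - m(m-1)e$.
This \emph{multiple} of $F$ has defect $m\,\delta(F)$.
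\end{enumerate}

We turn to the proof of Proposition~\ref{prop:reduce}.  Thicken each $a_i$ to
a solid tube $D^2 \times [0,1]$ that meets $F_0$ in $D^2\times\{0,1\}$,
compatibly with orientations, and let $F$ be the surface obtained by adding
the $n$ tubes.  Then $[F]=[F_0]$ and $\delta(F) = 0$.  The disks
$\Delta_i = D^2\times\{1/2\}$ have boundaries $c_i \subset F$ whose union does
not separate $F$, and $\Delta_i$ has a nowhere zero normal field that is
tangent to $F$ along~$c_i$.  The union of $F_0$ with the solid tubes collapses
both to $F_0 \cup \bigcup a_i$ and to $F \cup \bigcup\Delta_i$.  We may
therefore regard $Z$ as the complement of a regular neighborhood of
$Y_+ \cup F \cup \bigcup \Delta_i$.

\begin{lemma}
\label{lemma:model}
There is a regular neighborhood $V$ of $Y_+ \cup F$ with a symplectic form
$\omega$, and a primitive $\lambda'$ of $\omega$ on $V \setminus F$, with the
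following properties.  The surface $F$ is symplectic, the Liouville field of
$\lambda'$ points into $V$ along $\p_-V := \p V \setminus Y_+$, and the curves
$\tilde c_i = \Delta_i \cap \p_-V$ are Legendrian, with contact framing equal
to the framing given by~$\Delta_i$.  Moreover:
\begin{itemize}
\item
in case~(1), there are $\epsilon>0$ and a map
$\theta : W\setminus F \to \RR/\ZZ$, constant near $Y_-$, such that
$\lambda' + 2\epsilon\,d\theta$ extends smoothly over $F$ and restricts to a
contact form for $\xi_+$;
\item
in case~(2), the integral of $\lambda'$ over a shrinking positive meridian of
$F$ tends to~$-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Since the $c_i$ are jointly nonseparating, any collection of $1$--forms on
them is the restriction of a closed $1$--form on $F$ supported away from a
collar of~$\p F$.  In the tubular neighborhoods below we take the $\Delta_i$
to be radial, so $\tilde c_i$ is a section of the normal circle bundle
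over~$c_i$.

In case~(2), let $\rho$ be the squared norm on the normal bundle
$\pi: N \to F$.  As $F\cdot F>0$, there is a connection form $\vartheta$ on
$N\setminus F$, with period $1$ on the fibers, such that
$d\vartheta = -\pi^*\sigma$ for a positive area form~$\sigma$.  Set
$$
V = \{\rho \le 1/2\}, \qquad \lambda' = (\rho-1)\,\vartheta, \qquad
\omega = d\rho\wedge\vartheta + (1-\rho)\,\pi^*\sigma .
$$
Then $\omega$ extends symplectically over $F$, and the Liouville field
$(\rho-1)\,\p_\rho$ points inward.  By adding a closed form on $F$ to
$\vartheta$, we make each $\tilde c_i$ horizontal, and thus Legendrian.

In case~(1), the class dual to $F$ vanishes in $H^2(W,Y_-;\ZZ)$, so $F$ is the
regular zero set of a function $f : W \to \CC$ that equals $1$ near~$Y_-$.
Write $f = \sqrt{\rho}\, e^{2\pi i\theta}$.  The neighborhood theorem for
transverse links holds with any framing.  So after modifying $f$ near $Y_+$
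without changing its zero set, we may assume that $\xi_+$ has a contact form
$\alpha$ equal to $dz + \rho\,d\theta$ near $\p F$, where $z$ is a coordinate
along $\p F$, and that $f(t,y) = e^{t/2} f(0,y)$ on a collar
$[-2,0]\times Y_+$ disjoint from the~$\Delta_i$.  For small $\rho_0$, identify
$\{\rho \le \rho_0\}$ with the product of $F$ and a disk, using $f$ and a
projection to $F$ that extends~$(t,z)$.  Choose a primitive $\beta$ of a
positive area form on $F$ with $\beta = e^t dz$ in the collar.  The formulas
$$
\lambda =
\begin{cases}
e^t \alpha & \text{on $[-2,0]\times Y_+$,}\\
\beta + \rho\,d\theta & \text{on $\{\rho\le\rho_0\}$}
\end{cases}
$$
agree on the overlap and define a smooth form with $\omega = d\lambda$
symplectic.  For $0<\epsilon<\rho_0$, set
$$
V = \{t \ge -1\} \cup \{\rho \le \epsilon\}, \qquad
\lambda' = \lambda - 2\epsilon\,d\theta .
$$
On $\{0<\rho\le\rho_0\}$, the Liouville field of $\lambda'$ is the sum of the
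Liouville field of $\beta$ and $(\rho - 2\epsilon)\,\p_\rho$.  It thus
decreases $\rho$ along $\{\rho = \epsilon\}$ and increases $t$ in the collar.
On the rest of the collar it converges uniformly to $\p_t$ as
$\epsilon\to 0$.  For small $\epsilon$ it therefore points into $V$ along both
faces of $\p_-V$, and it still does after we round the corner.  The contact
form on the face $\{\rho=\epsilon\}$ is $\beta - \epsilon\,d\theta$.  We make
the $\tilde c_i$ Legendrian by adding to $\beta$ a closed form supported away
from the collar, which does not affect the choice of~$\epsilon$.

In both cases the contact planes along $\tilde c_i$ are transverse to the
circle fibers.  The contact framing is therefore the one given by the torus
over $c_i$.  So is the framing given by $\Delta_i$, because its normal field
projects to the normal of $c_i$ in~$F$.
\end{proof}

Stabilize each $\tilde c_i$ once to obtain a Legendrian knot $\Lambda_i$,
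which has $\tb = -1$ relative to~$\Delta_i$.  Let $(Y',\xi')$ be the result of
contact $(+1)$--surgery on all the $\Lambda_i$.  The surgery framing is the
contact framing of $\tilde c_i$, so a Legendrian push-off of $\tilde c_i$
bounds a disk in $Y'$ relative to which $\tb=0$.  Hence $\xi'$ is
overtwisted.

Contact $(+1)$--surgery is undone by Legendrian surgery \cite{DG01}.  There is
thus a Weinstein cobordism $C$ from $Y'$ to $\p_-V$ consisting of $n$
two-handles \cite{Wei91}, whose cocores are Lagrangian disks bounded by
the~$\Lambda_i$.  Relative to these disks one also has $\tb = -1$, so $C$ is
diffeomorphic to a regular neighborhood of $\p_-V \cup\bigcup\Delta_i$ in the
closure of $W \setminus V$.  We attach $C$ to $V$, after scaling down its
Liouville form and inserting a piece of the symplectization.  This extends
$\omega$ over a regular neighborhood $V'$ of
$Y_+\cup F\cup\bigcup\Delta_i$, and $\lambda'$ over $V'\setminus F$, with
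concave boundary $(Y',\xi')$.  Both $Y'$ and the complement $Z$ are connected.

Next we compare $J$ with an almost complex structure $J'$ on $V'$ that is
compatible with $\omega$ and makes $F$, $\xi_+$ and $\xi'$ complex.  We may
assume $J = J'$ along~$Y_+$.  The pair $(V',Y_+)$ is homotopy equivalent to a
relative $2$--complex, so the only obstruction to a homotopy from $J$ to $J'$
over $V'$, relative to $Y_+$, lies in
$$
H^2(V',Y_+;\ZZ) = H^2\big(F\cup\textstyle\bigcup\Delta_i,\,\p F;\,\ZZ\big).
$$
Twice this obstruction is the difference of the relative Chern classes.  The
$c_i$ form part of a basis of $H_1(F,\p F)$, so evaluation on $[F]$ identifies
this group with~$\ZZ$.  As $F$ has defect zero for both $J$ and $J'$, the
obstruction vanishes.  Extending the homotopy over $W$, we may assume
$J=J'$ on $V'$, which gives~(a).

Finally, suppose $J|_Z$ is homotopic to a Liouville structure.  Attach the
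latter to $V'$ as before.  We obtain a symplectic form $\omega$ on $W$
homotopic to $J$, with a primitive $\lambda'$ on $W\setminus F$ that restricts
to a contact form for~$\xi_-$.  In case~(1), $\lambda' + 2\epsilon\,d\theta$
is a global primitive with the required behavior at both ends.  In case~(2),
Stokes' theorem and the last assertion of Lemma~\ref{lemma:model} give
$\int_S\omega - \int_{\p S}\lambda' = S\cdot F$ for each relative $2$--cycle
$S$ in $(W,Y_-)$, so the class is dual to $[F]=[F_0]$.  This completes the
proof of Proposition~\ref{prop:reduce}.

To deduce the existence half of the main theorem we need two results of
Eliashberg.
\begin{enumerate}
\item[(E1)]
Suppose $Z$ is built from $[0,1]\times Y_-$ by attaching handles of index $1$
and $2$, and $\xi_-$ is overtwisted.  Then any almost complex structure on $Z$
that is adapted along $Y_-$ can be deformed, staying adapted along $Y_-$, to
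one compatible with a Weinstein structure whose concave boundary is $\xi_-$
and whose convex boundary is overtwisted.  See \cite{Eli90} and
\cite[Chapter~13]{CE12}; one overtwisted disk is used to adjust the framings
and rotation numbers of the attaching circles, and another is kept disjoint
from them.
\item[(E2)]
On a closed connected $3$--manifold, a path of plane fields joining two
overtwisted contact structures is homotopic with fixed ends to a path of
contact structures~\cite{Eli89}.  (This is proved there for paths that are
fixed near an overtwisted disk.  One reduces to that case by an isotopy,
since a loop of plane fields on a ball is contractible.)
\end{enumerate}
Together with Gray stability, they show that if $Z$ has only handles of index
$1$ and $2$ and both of its ends are overtwisted, then every adapted almost
complex structure on $Z$ is homotopic to a Liouville structure.

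Now let $W$ be any cobordism with two overtwisted ends.  Choose a handle
decomposition relative to $Y_-$ with no handles of index $0$ or $4$, and with
$n\ge1$ handles of index~$3$.  The boundary of an overtwisted disk has a
transverse push-off with $\slk = 1$.  Take $n$ disjoint copies of this unknot
in $Y_+$, push their Seifert disks into a collar, and join them by $n-1$ bands
as in~(ii).  The result is a null-homologous disk $F_0$ with
$\delta(F_0)=2n$.  It has only minima and saddles in the collar, so deleting
it adds only handles of index $1$ and $2$ to~$W$.  Attach the $n$
three-handles of the complement last, and slide the endpoints of their
cocores along the connected upper boundary onto the normal circle bundle
of~$F_0$.  These cocores then extend to arcs $a_1,\ldots,a_n$ for which the
manifold $Z$ in Proposition~\ref{prop:reduce} has only handles of index $1$
and~$2$.  By that proposition and the previous paragraph, every adapted almost
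complex structure on $W$ is homotopic to a Liouville structure.

For general $W$ and a surface as in the main theorem, apply
Proposition~\ref{prop:reduce} with any choice of arcs.  Both ends of $Z$ are
overtwisted, so we have just shown that the hypothesis of~(b) holds.  In
case~(2), rescaling gives every positive multiple of the class dual to the
surface.  This proves the ``if'' statements.

\section{Donaldson surfaces and pages}
\label{sec:donaldson}

The proof of Proposition~\ref{prop:compress} uses a relative form of
Donaldson's transversality theorem \cite{Don96}, due to Mohsen.  Let
$(X,\omega)$ be a closed symplectic manifold with a compatible almost complex
structure, and let $L \to X$ be a Hermitian line bundle with a connection
$\nabla$ of curvature $-2\pi i\omega$.  A sequence of sections $s_k$ of
$L^{\otimes k}$ is \emph{approximately holomorphic} if
$|\nabla^j s_k| = O(k^{j/2})$ and $|\nabla^j\bar\p s_k| = O(k^{j/2})$ for
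each~$j \ge 0$.  It is \emph{uniformly transverse} along a submanifold $N$ if
there is an $\eta>0$ such that, for large $k$, at every $x\in N$ with
$|s_k(x)|\le\eta$ the restriction of $k^{-1/2}\nabla s_k$ to $T_xN$ has a right
inverse of norm at most~$1/\eta$.

\begin{prop}[Mohsen \cite{Moh19}]
\label{prop:mohsen}
Given a closed real submanifold $N\subset X$, an approximately holomorphic
sequence $s_k$ and $\epsilon>0$, there is an approximately holomorphic
sequence $s_k'$, uniformly transverse along $N$, such that
$|s_k'-s_k| + k^{-1/2}|\nabla(s_k'-s_k)| \le \epsilon$ for large~$k$.
\end{prop}

Uniform transversality survives sufficiently small perturbations of this
kind, so it can be achieved along finitely many submanifolds at once.

Let $(W,\omega)$ be as in Proposition~\ref{prop:compress}.  Write $\alpha$ for
the contact form $\lambda|_{Y_-}$ and $R$ for its Reeb field.  There is a
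Hermitian line bundle $L\to W$ with a connection of curvature
$-2\pi i\omega$ and a trivialization near $Y_-$ in which
$\nabla = d - 2\pi i\lambda$, such that the relative Chern class is~$\kappa$.
In the Liouville case we take the trivial bundle with this connection.

To apply Proposition~\ref{prop:mohsen}, we place $W$ in a projective space.
Extend $(L,\nabla)$ in any way over the double $N$ of~$W$.  By the theorem of
Narasimhan and Ramanan \cite{NR61}, it is the pullback of the hyperplane
bundle with its standard connection under some map $N\to\CP^a$.  An embedding
of $N$ in an open hemisphere of the real sphere $S^b\subset\CC^{b+1}$ gives an
embedding $N\to\CP^b$ that induces the trivial connection.  Combining the two
by the Segre map, we obtain an embedding of $N$ in a projective space $X$ that
induces $(L,\nabla)$.  It is symplectic on $W$, so $J$ extends from $TW$ to a
compatible almost complex structure on~$X$.

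Fix a Legendrian knot $\Lambda\subset Y_-$ that bounds an embedded disk
$\Delta_0 \subset Y_-$ relative to which $\tb=0$.  The constant section $1$ of
$L^{\otimes k}$ is parallel along~$\Lambda$.  Following Auroux, Gayet and
Mohsen \cite{AGM01}, we start from sections concentrated along $\Lambda$.
Choose points $p$ on $\Lambda$ at spacing about $k^{-1/2}$, and add up
Donaldson's peak sections centered at these points, normalized to equal $1$
at~$p$.  In Darboux coordinates $w$ at $p$ and radial gauge, such a section is
a cutoff of $e^{-\pi k|w|^2/2}$.  Along $\Lambda$, the radial gauge differs
from the parallel one by a phase $O(k|w|^3)$.  The sum is therefore
approximately holomorphic, and on $\Lambda$ it differs by $O(k^{-1/2})$ from a
real function with a positive lower bound independent of~$k$.  Perturbing it
by Proposition~\ref{prop:mohsen}, we obtain sections $s=s_k$ that are uniformly
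transverse along $N$, $Y_+$ and $Y_-$, and satisfy
\begin{equation}
\label{eqn:real}
\operatorname{Re} s \ge c > 0 \quad\text{on $\Lambda$}
\end{equation}
with $c$ independent of~$k$.  We may assume $\eta<c/2$, and from now on $k$
is large.

The zero set $D = s^{-1}(0)\cap W$ is smooth, and its tangent planes are
within $O(k^{-1/2})$ of complex lines, so it is symplectic.  At a point of
$Y_\pm$ where $|s|\le\eta$, the map $k^{-1/2}\nabla s$ is bounded on $TY_\pm$
and has a bounded right inverse there.  Since $\xi_\pm$ has codimension one,
its restriction to $\xi_\pm$ has norm bounded below.  That restriction is also
complex linear up to $O(k^{-1/2})$, and hence
\begin{equation}
\label{eqn:iso}
\nabla s|_{\xi_\pm} \text{ is an orientation preserving isomorphism wherever
$|s|\le\eta$.}
\end{equation}
Thus $\p D = B_+ - B_-$ for positively transverse links $B_\pm\subset Y_\pm$,
and $D$ meets $\xi_\pm$ at an angle bounded below.  A small perturbation of
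$J$ through adapted structures makes $D$ complex, so $\delta(D)=0$.

The next lemma is a version of the construction of open books by Giroux and
Mohsen, cf.~\cite{Gir02}.

\begin{lemma}
\label{lemma:page}
The link $B_-$ has a Seifert surface $P\subset Y_-$, homologous relative to
$B_-$ to the closure of a fiber of $\arg s$, such that:
\begin{enumerate}
\item $P$ has no negative tangencies with $\xi_-$;
\item $\Lambda$ lies in the interior of $P$, which induces its contact
framing;
\item every component of $P\setminus\Lambda$ meets $B_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $Y_-$ we regard $s$ as a function, with $ds = \nabla s + 2\pi i k\,s\,\alpha$.
Hence
$$
d(\arg s)(R) = 2\pi k + O(k^{1/2}) \quad\text{on $\{|s|\ge\eta\}$.}
$$
By \eqref{eqn:real}, $\arg s$ restricts on $\Lambda$ to a function $g$ with
values in $(-\pi/2,\pi/2)$.  Take coordinates $(q,u,v)$ near $\Lambda$ with
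$q\in\Lambda$ and $R=\p_v$.  Since $|\nabla s| = O(k^{1/2})$, we have
$|s|\ge c/2$ for $|u|,|v|\le r$, where $r$ is a fixed multiple of $k^{-1/2}$.
Let $b$ be a bump function supported in $(-1,1)$ with $b(0)=1$, and define
$$
\phi = \arg s - g(q)\,b(u/r)\,b(v/r) : Y_-\setminus B_- \to \RR/2\pi\ZZ .
$$
The correction has derivative $O(k^{1/2})$ along $R$, so $d\phi(R)>0$ on
$\{|s|\ge\eta\}$.  On $\{0<|s|\le\eta\}$ we have $\phi=\arg s$, and
$d\phi|_{\xi_-}\ne0$ by~\eqref{eqn:iso}.  Therefore
$P = B_-\cup\phi^{-1}(0)$, cooriented by $d\phi$, is a Seifert surface in the
stated class.  It is positively transverse to $R$ where $|s|\ge\eta$, and is
nowhere tangent to $\xi_-$ where $|s|\le\eta$.  This gives~(1).  It also
gives~(2), since $\phi$ vanishes on $\Lambda$ and both $P$ and $\xi_-$ are
transverse to $R$ there.

Suppose a component $P'$ of $P\setminus\Lambda$ misses~$B_-$.  By
\eqref{eqn:iso}, the function $|s|$ has no critical point on
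$P\cap\{0<|s|<\eta\}$, so its minimum on the closure of $P'$ is at
least~$\eta$.  Then $d\alpha>0$ on $P'$.  But the boundary of $P'$ is empty or
consists of copies of $\Lambda$, so $\int_{P'}d\alpha=0$.  This contradiction
proves~(3).
\end{proof}

Attach the collar $([-3,0]\times Y_-,\,d(e^t\alpha))$ to $W$, and extend $J$ so
that it preserves $\xi_-$ on each level.  Up to diffeomorphism and homotopy,
this does not change $(W,J)$.  Lift $P$ to the graph $\widehat P$ of a function
$P\to[-1,0]$ that equals $-1$ outside a thin neighborhood of the boundary and
rises to $0$ along~$B_-$.  Lifts of this shape are used in \cite{Wen10} to make
pages of any genus holomorphic.  We need only the numerical consequence
$\delta(\widehat P)=0$, which can be checked directly.  Let $\tau$ be the
trivialization of $\xi_-$ along $B_-$ given by $\xi_-\cap TP$.  The normal
field of $P$ in $Y_-$ shows that $\widehat P\cdot\widehat P=0$ relative
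to~$\tau$.  By Lemma~\ref{lemma:page}(1), there is a vector field along $P$ that
is positively transverse to both $P$ and~$\xi_-$.  Projection along it
identifies $\xi_-|_P$ with $TP$, and $\tau$ with a field transverse to $\p P$.
Thus $\langle c_1(J),\widehat P\rangle=\chi(P)$, as required.

Let $\Sigma = D\cup\widehat P$, with the corner along $B_-$ smoothed.  Then
$\p\Sigma=B_+$ and $\delta(\Sigma)=0$.  To find its class, extend $s$ over the
collar as $s(y)+Ct$ with $C>\max|s|$.  On the new boundary this is homotopic to
a constant through nowhere zero functions, and its zero set in the collar is a
graph over the closure of $\{\arg s=0\}$.  Hence $\Sigma$ is dual to the
relative Chern class $k\kappa$ of~$L^{\otimes k}$.

The disk
$$
\Delta = \big([-2,-1]\times\Lambda\big) \cup \big(\{-2\}\times\Delta_0\big)
$$
meets $\Sigma$ only in its boundary.  By Lemma~\ref{lemma:page}(2) and
$\tb=0$, the normal field of $\p\Delta$ in $\Sigma$ extends to a nowhere zero
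normal field of~$\Delta$.  We can therefore replace an annulus around
$\p\Delta$ in $\Sigma$ by two disjoint parallel copies of~$\Delta$.  The
resulting surface $F$ has the same boundary and class as $\Sigma$, and
$\delta(F)=2$.  By Lemma~\ref{lemma:page}(3), every component $F'$ of $F$
contains a component of~$D$.  If $F'$ is closed, Stokes' theorem in the collar
gives
$$
\int_{F'}\omega = \int_{F'\cap D}\omega + \int_{F'\cap B_-}\alpha > 0 .
$$
This proves Proposition~\ref{prop:compress}.

To finish the proof of the main theorem, it remains to make $F$ connected.
In case~(1), $\omega$ is exact, so $F$ has no closed components.  Joining its
components by bands as in~(ii) gives a connected null-homologous surface with
nonempty boundary and defect~$2$.

In case~(2), if the class of the cap structure is not rational, we first make
it so by adding to $\omega$ a small closed form supported in the interior.
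After rescaling, Proposition~\ref{prop:compress} applies.  The components
$F_1,\ldots,F_\ell$ of $F$ satisfy
$$
F_j\cdot F_j = F_j\cdot F = k\int_{F_j}\omega>0 .
$$
Replace each by its $m$--fold multiple as in~(iii), and join the results by
$\ell-1$ tubes.  We obtain a connected surface dual to $mk\kappa$ with defect
$2m-2(\ell-1)$, which is positive for $m\ge\ell$.  The main theorem follows.

\begin{proof}[Proof of Corollary~\ref{cor:bplus}]
The class of a cap structure has positive square, so $b^+>0$ is necessary.
Conversely, let $F\subset W$ be a closed connected surface with $F\cdot F>0$.
As $W$ has nonempty boundary, each of its spin$^c$ structures comes from an
almost complex structure.  Twisting by a large negative multiple of the class
dual to $F$, we find one with $\langle c_1(J),F\rangle<\chi(F)+F\cdot F$.  By
\cite{Eli89}, its complex tangencies along the boundary are homotopic to an
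overtwisted contact structure.  The main theorem now gives a cap structure in
any positive multiple of the class dual to~$F$.  For the second statement,
apply this to the complement of a ball.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symplectic}]
Let $W$ be the complement of a ball around the point, and homotope $J$ so that
it is adapted to an overtwisted contact structure.  Rescale so that
$[\omega_0]$ has an integral lift.  By \cite{Don96}, all large multiples of
this lift are dual to connected $\omega_0$--symplectic surfaces $S$, which we
may assume lie in~$W$.  Their defect with respect to $J$ is
$$
\delta(S) = \langle c_1(\omega_0)-c_1(J),\,S\rangle ,
$$
so the stated inequality is sufficient.  Conversely, if the form exists, then
some connected surface of positive defect is dual to a positive multiple
of~$[\omega_0]$.  By~(iii), a large and sufficiently divisible multiple $F$ of
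it has positive defect and the same integral class as one of the surfaces~$S$.
The symplectic Thom theorem \cite{OS00} says that $S$ minimizes genus in its
class, and so $\delta(S)\ge\delta(F)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CP2}]
A Darboux ball in $Y_+$ contains a transverse right-handed trefoil with
$\slk=1$.  In an adjacent $4$--ball it bounds an immersed disk with one double
point, which is positive.  Perform the connected sum with $\CP^2$ at this
point, and replace the two local sheets by two oppositely oriented lines,
punctured at their intersection.  The result is an embedded null-homologous
disk with defect~$2$, so case~(1) of the main theorem applies.
\end{proof}

\end{document}
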